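# The Hassett–Keel program for α > 5/9

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge4$ and every rational $\alpha\in(5/9,1]$, we show that the log canonical model $\overline M_g(\alpha)$ is the good moduli space of an explicit stack of curves with singularities of type $A$. In arbitrary genus this was known only for $\alpha>2/3-\varepsilon$. We also determine the critical values. All the predicted values occur, but so do others: their number is unbounded as $g\to\infty$, and some depend on the parity of $g$.

## 1. Introduction

We work over $\mathbb C$. The Hassett–Keel program asks for a modular interpretation of
$$\overline M_g(\alpha)=\operatorname{Proj}\bigoplus_n H^0\big(\overline{\mathcal M}_g,\,n(K+\alpha\delta)\big).$$

### Previous results

For $\alpha>9/11$ the model is $\overline M_g$ [CH]. Hassett and Hyeon [HH] solved the problem for $\alpha>7/10-\varepsilon$. Alper, Fedorchuk, Smyth and van der Wyck [AFSW] solved it for $\alpha>2/3-\varepsilon$, which is the best previous result in arbitrary genus. The program is complete for $g\le4$; see [ADLW] and its references.

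Hyeon [Hy] conjectured the values at which the singularities $A_n$ appear. Alper, Fedorchuk and Smyth [AFS] gave a conjectural outline down to $\alpha=5/9$, where singularities of type $D$ are expected.

Alper and Halpern-Leistner [AHL] asked whether the right stacks are cut out by an intrinsic Hilbert–Mumford criterion. Tasin and Viviani [TV] proved this for $\alpha>9/11$, and proved one inclusion for $\alpha>2/3-\varepsilon$. Gori, Modin and Pernice [GMP] constructed proper moduli spaces of curves with singularities up to $A_5$, but these are not projective.

### Stable curves

Throughout, $g\ge4$ and $\alpha\in(5/9,11/12)$ is rational. Put
$$s=\frac{11-12\alpha}{2-\alpha}\in(0,3),\qquad\text{so that}\qquad K+\alpha\delta=(2-\alpha)(\kappa-s\lambda).$$

Let $\mathcal A_g$ be the stack of connected reduced projective curves of genus $g$ with $\omega$ ample and only singularities $A_n: y^2=x^{n+1}$. It is smooth, irreducible and of finite type (see [GMP]). The complement of $\overline{\mathcal M}_g$ in it has codimension two.

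For $h\ge0$ put
$$\beta_{2h}=sh^2-(2h-1)^2,\qquad \beta_{2h+1}=s\,\tfrac{h(h+1)}2-2h^2 .$$
Let $X\in\mathcal A_g$.

* A *dangling line* at a singular point $q$ is an open subset $D\cong\mathbb A^1$ of $X$ with closure $D\cup\{q\}$. If $q$ has type $A_n$, its *weight* $\beta(q)$ is $\beta_n$ plus the number of dangling lines at $q$.
* A *link* of type $n\ge2$ is an open subset $U\subset X$ isomorphic to an affine curve $y^2=f(x)$ with $\deg f=n+1$. Repeated roots are allowed. Its *ends* are the points of $\overline U\setminus U$. Its *weight* $\beta(U)$ is $\beta_n$ plus the number of ends that are smooth points of $X$.

**Definition.** The curve $X$ is *$\alpha$-stable* if:

* **(a)** $\beta(q)\ge0$ for every singular point $q$;
* **(b)** for all pairwise disjoint links $U_1,\dots,U_l$ we have $\sum_i\beta(U_i)\le\sum_q\beta(q)$, where $q$ runs over the singular points that are an end of some $U_i$.

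A link of type 3 with a smooth end becomes a link of type 2, of the same weight, when that end is added. With this understood, all weights not in the following table are negative.

| weight | singular point | link |
|---|---|---|
| $0$ | node | |
| $s-1$ | $A_2$ | elliptic tail |
| $s-2$ | $A_3$ | elliptic bridge |
| $4s-9$ | $A_4$ | genus 2 Weierstrass tail |
| $3s-8$ | $A_5$ | genus 2 bridge at conjugate points |
| $3s-7$ | $A_5$ with a dangling line | genus 2 non-Weierstrass tail |
| $9s-25$ | $A_6$ | hyperelliptic genus 3 Weierstrass tail |
| $6s-17$ | $A_7$ with a dangling line | hyperelliptic genus 3 non-Weierstrass tail |

### Results

A *test configuration* of $X$ is a flat proper $\mathbb G_m$-equivariant family over $\mathbb A^1$ with fibre $X$ over $1$. Its *weight* is the degree of $\kappa-s\lambda$ on its extension to $\mathbb P^1$ that is trivial at infinity.

**Theorem A.** *For $X\in\mathcal A_g$ the following are equivalent.*

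1. *$X$ is $\alpha$-stable.*
2. *Every test configuration of $X$ with central fibre in $\mathcal A_g$ has nonnegative weight.*
3. *Every test configuration of $X$ whose central fibre is reduced and Gorenstein, with $\omega$ ample, has nonnegative weight.*
4. *Some section of a positive multiple of $K+\alpha\delta$ on $\mathcal A_g$ does not vanish at $X$.*

*These curves form an open substack $\overline{\mathcal M}_g(\alpha)\subset\mathcal A_g$. Its good moduli space is the projective variety $\overline M_g(\alpha)$, and $K+\alpha\delta$ descends to an ample class on it.*

By the classification in [TV], a smoothable reduced Gorenstein curve with $\omega$ ample that satisfies (3) has only singularities of type $A$ when $\alpha>5/9$. Together with this, Theorem A answers [TV, Question 1.1] affirmatively for unpointed curves in our range. Our proofs do not use that classification.

Call $\alpha$ *critical* in genus $g$ if the stack $\overline{\mathcal M}_g(\alpha)$ is not constant near $\alpha$.

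**Theorem B.** *Every critical value greater than $5/9$ is in the following list.*

1. *$\dfrac{5n+2}{9n+1}$ for $n\ge1$, $n\ne4$. These are $\frac7{10},\frac{12}{19},\frac{17}{28},\frac{27}{46},\frac{32}{55},\frac{37}{64},\frac{42}{73},\dots$*
2. *$\frac9{11},\ \frac23,\ \frac{19}{29},\ \frac{49}{83},\ \frac{59}{101},\ \frac{69}{119},\ \frac{79}{137}$.*
3. *For odd $g$ only: $\frac{45}{68},\ \frac{31}{48},\ \frac7{12}$.*
4. *For even $g$ only: $\frac{101}{174},\ \frac{121}{210}$.*

*Conversely, each listed value is critical for all sufficiently large $g$, of the stated parity in (3) and (4).*

This confirms all of Hyeon's values above $5/9$, namely $\frac9{11},\frac7{10},\frac23,\frac{17}{28},\frac{49}{83}$. It also confirms the nine values above $5/9$ tabulated in [AFS], and shows that this table is incomplete. For example, for odd $g\ge5$ the first critical value after $2/3$ is $45/68$, not $19/29$.

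We do not treat $\alpha\le5/9$.

### Method

We replace the Hilbert scheme by a compactified frame bundle of the Hodge bundle. Semistable reduction then becomes the minimization of a convex function of a lattice of differentials. The main step, Theorem 3.1, shows that for $s<3$ every minimizer comes from a family in $\mathcal A_g$. The linearization we use is only nef, and §4 supplies the GIT needed for this.

The description of semistable reduction by minimal heights appears in [Zh, WX]. Our use of Clifford's inequality is inspired by [Xi].

## 2. Lattices of differentials

Let $\mathbb K$ be the field of Puiseux series in $t$, and $R$ its valuation ring. All data are defined over some $\mathbb C((t^{1/n}))$, and we enlarge $n$ freely. Lengths are normalized so that $R/t^aR$ has length $a$.

Let $C$ be a smooth curve of genus $g$ over $\mathbb K$. Models of $C$ are normal and projective, with reduced special fibre. We use the standard dictionary between models and the Berkovich curve $C^{\rm an}$ [BL, BPR]. For a model $\mathcal X$ with special fibre $X$:

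* the components $X_v$ of $X$ correspond to a finite set of *vertices* $v\in C^{\rm an}$;
* the closed points $q\in X$ correspond to the components $\Omega_q$ of the complement of the vertices;
* the branches $p$ at $q$ correspond to the directions from vertices into $\Omega_q$.

A *metric* is a $\mathbb Q$-line bundle on a model extending $\omega_C$, taken up to pullback. Two metrics differ by a vertical divisor, which we regard as a piecewise linear function $f$ on $C^{\rm an}$. The maximum of two metrics corresponds to the sum of the two subsheaves of $\omega_C$, or of a power of $\omega_C$.

Put $\mu_L=\sum_v\deg(L|_{X_v})\delta_v$. If $\Delta f$ denotes the sum of the outgoing slopes of $f$, then $\mu_{L+f}=\mu_L+\Delta f$, and
$$(L+f)^2-L^2=\int f\,d(\mu_L+\mu_{L+f})=2\int f\,d\mu_L-\int (f')^2. \tag{2.1}$$

Let $\omega_{\rm st}$ be the dualizing sheaf of the stable model. Let $\mu_{\rm st}$ be its measure and $\Gamma$ the skeleton of the stable model. Define the *energy* of a metric by $E(L)=L^2-\omega_{\rm st}^2$.

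If $L\le L'$ are nef and $L$ is a line bundle, then
$$E(L')-E(L)\ge\max(L'-L). \tag{2.2}$$
Indeed, on the set where $f=L'-L$ is maximal, $\Delta f$ has negative mass unless $f$ is constant. In either case $\mu_L$ has mass at least 1 there, and (2.1) applies.

For a lattice $\Lambda\subset H^0(C,\omega_C)$, let $FS(\Lambda)$ be the metric generated by $\Lambda$. Put
$$L_\Lambda=\max(FS(\Lambda),\omega_{\rm st}),\qquad E(\Lambda)=E(L_\Lambda).$$
The line bundle $L=L_\Lambda$ has all large powers globally generated. It therefore descends to an ample line bundle on a model $\mathcal X$.

From now on, vertices are those of this model. Put $d_v=\deg L|_{X_v}$. Call $v$ *inner* if $v\in\Gamma$, and *outer* otherwise. A point lies *behind* an outer vertex $v$ if its path to $\Gamma$ passes through $v$. Put
$$\psi=L-\omega_{\rm st}\ge0,\qquad e=\psi-\operatorname{dist}(\cdot,\Gamma).$$
The function $\psi$ has integer slopes, and $\Delta\psi=\mu_L-\mu_{\rm st}$. We record three facts.

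**(P1)** On each $\Omega_q$ the function $\psi$ is superharmonic, hence identically zero or everywhere positive. Let $\Sigma\subset X$ be the set of points $q$ for which it is positive. Then $\Lambda$ generates $L$ along $\Sigma$. For a direction $p$ at $v$, let $m_p$ be the slope of $\psi$ if $\psi(v)=0$, and put $m_p=\infty$ otherwise. Thus $m_p\ge1$ exactly when $p$ lies over $\Sigma$.

**(P2)** Off $\Gamma$, the slope of $\psi$ towards $\Gamma$ is the $\mu_L$-mass at or behind the given point. In particular, $\psi$ does not increase as one moves away from $\Gamma$. An outer vertex with $\psi=0$ has no other vertex behind it.

**(P3)** On a semistable model, the dualizing sheaf is $\omega_{\rm st}+\operatorname{dist}(\cdot,\Gamma)$ along each component. Hence $L=\omega_{\mathcal X}(\sum e(v)X_v)$ as reflexive sheaves. Let $\sigma$ generate $L$ at $q$, and let $p$ be a branch of $X_v$ at $q$. By adjunction on a semistable model, the form $t^{e(v)}\sigma|_{X_v}$ has a pole of order $1+\partial_pe$ at $p$.

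### Shrinking a lattice

A *weighted basis* is a basis $\sigma_i$ of $\Lambda$ with rational weights $w_i\ge0$, not all zero. It defines lattices $\Lambda_\varepsilon=\bigoplus t^{\varepsilon w_i}R\sigma_i$.

For a point $p$ of the normalization of $X_v$, consider the points
$$(\operatorname{ord}_p\sigma_i,\,w_i)\ \text{ for }\sigma_i|_{X_v}\ne0,\qquad\text{and}\qquad(m_p,0)\ \text{ if }\psi(v)=0 .$$
Orders are taken as sections of $L$. Let $w_v$ be the least second coordinate of these points. Let $n_p$ be the largest convex nonincreasing function on $[0,\infty)$ lying below them. Define
$$c_v=2d_vw_v+\sum_p2\int_0^\infty(n_p-w_v).$$
Since $n_p$ is linear on $[0,1]$, we have
$$c_v\ge n_p(0)\quad\text{for every }p. \tag{2.3}$$

**Lemma 2.1.** *For small $\varepsilon>0$ we have $E(\Lambda)-E(\Lambda_\varepsilon)=\varepsilon\sum_vc_v$.*

*Proof.* Let $\nu_i$ be the valuation of $\sigma_i$ as a section of $L$, regarded as a function on $C^{\rm an}$. Then
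$$f:=L-L_{\Lambda_\varepsilon}=\min\big(\psi,\ \min_i(\varepsilon w_i+\nu_i)\big).$$
We have $f(v)=\varepsilon w_v$. At small distance $u$ from $v$ in direction $p$, the function $f$ is the minimum of $\varepsilon w+ju$ over the points $(j,w)$ listed above. The integral of $(f')^2$ over this segment is $2\varepsilon\int(n_p-w_v)$.

On each $\Omega_q$, each of $\psi$ and the $\nu_i$ is identically zero or everywhere positive. So for small $\varepsilon$, the function $f$ is locally constant off these initial segments. Now apply (2.1). ∎

## 3. Recognizing curves with singularities of type A

**Theorem 3.1.** *Suppose that every weighted basis of $\Lambda$ satisfies*
$$\sum_vc_v<3\sum_iw_i. \tag{3.1}$$
*Then $X\in\mathcal A_g$ and $L=\omega_{\mathcal X}$.*

*Proof.* **Step 1: multiplicities.** Let $q\in\Sigma$. Choose a basis in which $\sigma_2,\dots,\sigma_g$ vanish at $q$, and take the weights $(1,0,\dots,0)$. Then all $w_v$ are zero, because $\Lambda$ generates the ample bundle $L|_{X_v}$ whenever $\psi(v)>0$.

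Put $o_p=\min_{i\ge2}\operatorname{ord}_p\sigma_i$. Then (3.1) gives
$$\sum_p\min(m_p,o_p)\le2. \tag{3.2}$$
Each branch at $q$ contributes at least 1, and its multiplicity is at most $o_p$. So $q$ has at most two branches. If it has two, then any singular branch has $m_p=1$.

**Step 2: the maximum of $e$.** Let $Y$ be a connected component of the union of those $X_v$ for which $e(v)$ is largest. *We claim that $Y$ has a vertex with $\psi(v)=0$.*

Suppose not. Then $Y\subset\Sigma$. Let $d=\deg L|_Y$, and let $r\ge2$ be the dimension of the image of $\Lambda$ in $H^0(Y,L)$. Give weight 1 to $r$ sections spanning this image, and complete them to a basis by sections of weight 0 that vanish on $Y$.

If $Y=X$, then (3.1) gives $4g-4<3g$, which is false. Otherwise (3.1) and (2.3) give
$$2d+1<3r. \tag{3.3}$$

Multiplication by $t^{\max e(v)}$ maps $L$ to $\omega_{\mathcal X}$. This map is nonzero on each component of $Y$ and zero on the adjacent components. It therefore induces an injection $L|_Y\to\omega_Y$.

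Let $D$ be the divisor of a general section of $L|_Y$. The restriction $H^0(\omega_Y)\to\omega_Y|_D$ has rank $h^0(L|_Y)-1$ on the subspace $H^0(L|_Y)$. Its total rank is $d+1-h^0(L|_Y)$ by duality. Hence $d\ge2r-2$, and (3.3) forces $r=d=2$.

Now apply (3.2) at a point where $Y$ meets another component. The branches of $Y$ contribute 2 in total, and the other component contributes at least 1. This contradiction proves the claim.

It follows that $e(v)\le0$ at every vertex. In particular, *$\psi=e=0$ at inner vertices*.

**Step 3: points all of whose branches are inner.** Near such a point $q$ we have $L=\omega_{\mathcal X}$ by (P3), so $q$ is Gorenstein.

If $q\notin\Sigma$, a generator of $\omega_X$ has at most simple poles. Then $q$ is smooth or a node.

If $q\in\Sigma$, each branch $p$ points along $\Gamma$ by (P2). The generator has a pole of order $m_p+1$ there.

* Suppose $q$ has one branch. Then $m_p+1$ is twice the $\delta$-invariant. By (3.2), either $o_p\le2$, or $m_p=1$ and $q$ is an ordinary cusp.
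* Suppose $q$ has two branches. A form with simple poles and opposite residues is a local section of $\omega_X$. Dividing it by the generator gives a function of order $m_p$ on each branch $p$. So a branch with $m_p=1$ is smooth. By Step 1, both branches are smooth.

In all cases $q$ has multiplicity at most two, so it is smooth or of type $A$.

**Step 4: outer vertices.** Let $v'$ be an outer vertex with no vertex strictly between it and $\Gamma$. Let $p'$ be its direction towards $\Gamma$, and let $q$ be the corresponding point of $X$. Let $j'\ge1$ be the slope of $\psi$ along $p'$.

By (P2), $\psi$ is positive at the point of $\Gamma$ nearest to $v'$. That point is therefore not a vertex. So $q\in\Sigma$, and $\Omega_q$ meets $\Gamma$.

Suppose first that $p'$ is the only branch at $q$. Then all other vertices lie behind $v'$ and have smaller $e$. Step 2 gives $\psi(v')=0$. So $v'$ is the only vertex, and $m_{p'}=2g-2\ge6$.

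The curve $X$ is then rational, with $q$ as its only singularity. By (3.2), $q$ has type $A_{2g}$, so orders of vanishing below 6 are even. Choose a basis whose finite orders at $p'$ are distinct, with weights $\max(6-\operatorname{ord}_{p'},0)$. Then $\sum w_i\le12$ and $c_{v'}\ge36$. This contradicts (3.1).

So $q$ has a second branch $p$, at a vertex $v$. Let $j\ge1$ be the slope of $\psi$ along $p$. Choose a semistable model $\pi:\mathcal W\to\mathcal X$ and put $F=\pi^{-1}(q)$. Then
$$j+j'=\mu_{\rm st}(\Omega_q)=\deg\omega_{\rm st}|_F .$$
Put $h=h^0(F,\omega_{\rm st}|_F)$. There are two cases.

* **Case I: $v$ is inner.** The components of $F$ in $\Gamma$ form a connected curve $F'$, and $\omega_{\rm st}|_F$ is the pullback of $\omega_{F'}(p)$. So $j+j'=2h-1$.
* **Case II: $v$ is outer.** Then $p$ points towards $\Gamma$, and $\Gamma\subset\Omega_q$. So $j+j'=2g-2$ and $h=g$. This case is symmetric in $v$ and $v'$.

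*Claim 1. If the branch $p$ is smooth, then $e(v)\le e(v')$. The same holds with the branches exchanged.*

Suppose $e(v)>e(v')$, and let $\sigma$ generate $L$ at $q$. Then $t^{e(v)}\sigma$ gives a local section of $\omega_X$ supported on the smooth branch $p$. Such a section is regular on that branch. But by (P3) it has a pole.

*Claim 2. If the branch $p'$ is smooth and $\psi(v)=0$, then $j'\le h-1$.*

Work over a discrete valuation ring over which everything is defined, and rescale so that $t$ is a uniformizer. Put $a=\psi(v')$. Let $M$ be the stalk of $L$ at $q$, and let
$$M'=\{\sigma\in M:\ t^a\sigma\in(\pi_*\omega_{\rm st})_q\},\qquad Q=M/M'.$$
The modules $M$ and $M'$ agree in codimension one, so $Q$ has finite length. Hence $\dim Q/tQ=\dim Q[t]$, where $Q[t]$ is the kernel of $t$.

Let $\iota=1$ if all sections of $\omega_{\rm st}|_F$ vanish at $p'$, and $\iota=0$ otherwise.

If $\sigma$ represents an element of $Q[t]$, then $t^{a+1}\sigma$ is a section of $\omega_{\rm st}$ near $F$ that vanishes on $X_v$ and $X_{v'}$. If it also vanishes on $F$, then it is divisible by $t$, and $\sigma\in M'$. So $Q[t]$ embeds in the space of sections of $\omega_{\rm st}|_F$ vanishing at $p'$. This gives
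$$\dim Q[t]\le h-1+\iota .$$

On the branch $p'$, every element of $M'$ vanishes to order at least $j'+\iota$ as a section of $L$. Since this branch is smooth, elements of $M$ attain every order. Hence $\dim Q/tQ\ge j'+\iota$, and the claim follows.

*Claim 3. Both branches are smooth.*

By Step 1, a singular branch has $\psi=0$ at its vertex and has slope 1. Since $j+j'\ne2$, at most one branch is singular.

Suppose $p$ is singular, so that $j=1$. In Case I, Claim 2 gives $1\le j'=2h-2\le h-1$. In Case II it gives $2g-3\le g-1$. Both are impossible. In Case II, symmetry also excludes a singular $p'$.

In Case I, a singular $p'$ would give $e(v')<0=e(v)$. This contradicts Claim 1, and proves Claim 3.

Thus $e(v)=e(v')$, and $q$ has type $A_{2k+1}$ for some $k$. A generator of $\omega_X$ has poles of order $k+1$ on both branches. By (P3), $k=j'+1$. Moreover $j=k$ in Case I, and $j=j'=g-1$ in Case II.

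*Claim 4. We are in Case I, and no other vertex lies behind $v'$.*

Suppose not. In Case I we then have $j'\ge2$. In Case II, Step 2 lets us assume $\psi(v)=0$. So in both cases $\psi(v)=0$, $m_p\ge3$ and $k\ge3$.

A function of order at most 2 on one branch at $q$ therefore has the same order on the other. Choose a basis whose finite orders at $p$ are distinct, with weights $\max(3-\operatorname{ord}_p,0)$. Then $\sum w_i\le6$ and $c_v\ge9$. Let $c'$ be the sum of the contributions of $v'$ and the vertices behind it. By (3.1), $c'<9$.

If $\psi(v')=0$, we are in Case II and $m_{p'}\ge3$, which gives $c'\ge9$. So $\psi(v')>0$.

Put $d=d_{v'}$. Let $b$ be the largest order at $p'$ of a basis element that is nonzero on $X_{v'}$. Then $1\le b\le d$. If $b\ge3$, then again $c'\ge9$. So $b\le2$ and $w_{v'}=3-b$, and
$$c_{v'}\ge2d(3-b)+b^2 .$$
Since $c'<9$, we get $d=b\le2$.

There is now another vertex behind $v'$: by assumption in Case I, and because $j'\ge3$ in Case II. Take such a component meeting $X_{v'}$. The intersection point lies in $\Sigma$, and all basis elements of weight less than $3-b$ vanish there. By (2.3), this component contributes at least $3-b$.

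If $b=2$, this gives $c'\ge9$. If $b=1$, it gives $c'\ge7$; but then no basis element has order 2, so $\sum w_i\le5$. Both contradict (3.1). This proves Claim 4.

Consequently every outer vertex has $e=0$, and its component contains just one singular point of $X$, which has type $A$. Together with Step 3 and (P3), this proves the theorem. ∎

## 4. GIT with a nef linearization

Let $G$ be a connected reductive group. Let $N$ be a linearized $\mathbb Q$-line bundle on a projective $G$-variety.

A $\mathbb K$-point $x$ extends over $R$, and so determines a lattice in the line $N_x$. The linearization identifies these lines along the orbit $G(\mathbb K)x$. The *height* $\operatorname{ht}_N(x)$ is the length of this lattice relative to a fixed one; larger lattices have larger height. Call $x$ *minimal* if it minimizes the height on its orbit.

Write $\operatorname{wt}_N(z,\rho)$ for the Hilbert–Mumford weight. We use three standard facts.

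**(H1)** Let $x$ have reduction $z$. The function $\tau\mapsto\operatorname{ht}_N(\rho(t^\tau)x)$ on $\mathbb Q_{\ge0}$ is piecewise linear, with initial slope $\operatorname{wt}_N(z,\rho)$. It is convex if $N$ is nef. For small $\tau>0$, the reduction of $\rho(t^\tau)x$ is $\lim_{t\to0}\rho(t)z$.

**(H2)** Fix a maximal torus and finitely many linearized bundles. As $z$ varies, only finitely many functions $\operatorname{wt}(z,\cdot)$ on the cocharacters of the torus occur. They are all linear on the cones of one rational fan.

**(H3)** If $N$ is nef, then $x$ is minimal if and only if its reduction satisfies $\operatorname{wt}_N(z,\rho)\ge0$ for all $\rho$.

For very ample bundles, (H1) and (H2) are read off from coordinates. The general case follows by additivity, and convexity for nef bundles follows by taking limits. Fact (H3) follows from (H1) and the Cartan decomposition.

Now let $P$ be a smooth irreducible quasi-affine $G$-variety. Embed it in a representation, take the projective closure, and resolve equivariantly. This gives a smooth projective $G$-variety $Z\supset P$ with a very ample invariant divisor $A$, not necessarily effective, supported in $Z\setminus P$. Let $\chi$ be the linearized $\mathbb Q$-line bundle given by a rational character of $G$.

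**Proposition 4.1.** *Let $f:Z'\to Z$ be an equivariant birational morphism from a smooth projective variety, which is an isomorphism over a dense invariant open set $P^\circ\subset P$. Let $D$ be an invariant nef $\mathbb Q$-divisor on $Z'$ supported off $f^{-1}P$, and put $N=D+\chi$. Assume:*

* *$\operatorname{wt}_N(z,\rho)>0$ for all $z\in P^\circ$ and all nontrivial $\rho$;*
* *every minimal $x\in P^\circ(\mathbb K)$ has reduction in $P$.*

*Let $P^{ss}\subset P$ be the set where some invariant section on $P$ of a positive multiple of $\chi$ is nonzero. Then:*

1. *every orbit in $P^\circ(\mathbb K)$ contains a minimal point;*
2. *a point of $P^\circ(\mathbb K)$ is minimal if and only if it reduces into $P^{ss}$;*
3. *$[P^{ss}/G]$ has the projective good moduli space $\operatorname{Proj}\bigoplus_nH^0(P,n\chi)^G$, on which $\chi$ is ample.*

*Proof.* **Existence of minimal points.** Let $A'$ be ample and linearized on $Z'$, and let $\eta>0$ be small. By (H2), the points of $P^\circ$ are stable for $N+\eta A'$, and every semistable point for $N+\eta A'$ has nonnegative $N$-weights. Semistable reduction and (H3) give (1).

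**Approximation of $D$.** We use an algebraic form of Demailly approximation. For $m$ such that $mD$ is integral, put
$$J_m=f_*\mathcal O(K_{Z'/Z}+mD).$$
This is an invariant fractional ideal, trivial on $P$.

Kawamata–Viehweg vanishing gives $H^i(Z,K_Z\otimes J_m(jA))=0$ for $i,j>0$. By Castelnuovo–Mumford regularity, $J_m(aA)$ is globally generated for some $a$ independent of $m$.

Let $Z_m\supset P$ be the normalized blow-up of $J_m$, and write $J_m\mathcal O_{Z_m}=\mathcal O(D_m)$. Then $H_m=(D_m+(a+1)A)/m$ is ample.

Let $K^\partial$ be the part of $K_{Z'/Z}$ lying over $Z\setminus P$. We claim that, on a common model,
$$mD\le D_m\le mD+K^\partial .$$
The second inequality holds because local sections of $J_m$ are regular on $P$.

The first is local on $Z$, so after subtracting a principal divisor we may assume $mD\le0$. Choose an effective exceptional divisor $F$ with $-F$ relatively ample. For small rational $\eta>0$ and divisible $l$, there is an ideal $\mathfrak a$ with $\mathfrak a\mathcal O_{Z'}=\mathcal O(l(mD-\eta F))$. Its multiplier ideal $\mathcal J(\mathfrak a^{1/l})$ is $J_m$. Subadditivity [La, §9.5] gives
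$$\mathfrak a\subset\mathcal J(\mathfrak a)\subset\mathcal J(\mathfrak a^{1/l})^l=J_m^l .$$
So $mD-\eta F\le D_m$. Letting $\eta\to0$ proves the claim.

Hence there is an effective invariant divisor $B$ on $Z'$, supported off $f^{-1}P$ and independent of $m$, such that
$$-B/m\le H_m-D\le B/m. \tag{4.1}$$

**Comparison of semistable points.** Let $x$ be minimal, with reduction $z\in Z'$. Suppose $\operatorname{wt}_N(z,\rho)=0$. By (H1), $\rho(t^\tau)x$ is minimal for small $\tau$. So $\lim\rho(t)z$ lies over $P$, and $\operatorname{wt}_B(z,\rho)=0$.

Apply this to the rays of the fan in (H2). We obtain a constant $C_0$, independent of $x$ and $\rho$, with $\operatorname{wt}_B(z,\rho)\le C_0\operatorname{wt}_N(z,\rho)$.

Fix $m>C_0$ and put $H=H_m+\chi$. The divisors in (4.1) all have order zero along $x$. So (4.1) and (H1) give
$$\operatorname{wt}_H(f(z),\rho)\ge(1-C_0/m)\operatorname{wt}_N(z,\rho).$$
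Thus $f(z)$ lies in the semistable locus $Z_m^{ss}$ of $H$, and all its limits of weight zero lie in $P$. In particular, the closed orbit in the closure of $Gf(z)$ in $Z_m^{ss}$ lies in $P$.

Now let $y\in Z_m^{ss}$ be arbitrary. Write it as the reduction of some $x\in P^\circ(\mathbb K)$, and let $\gamma x$ be minimal. The reductions of $x$ and $\gamma x$ have the same image in $Z_m/\!\!/G$. So the closure of $Gy$ meets the invariant open set $P$, and $y\in P$.

The heights for $H$ and $N$ agree at points reducing into $P$. Since $x$ and $\gamma x$ are both $H$-minimal, $x$ is also $N$-minimal. Therefore $Z_m^{ss}\subset P$, and the minimal points are exactly those reducing into $Z_m^{ss}$.

Finally, the restriction maps
$$H^0(Z_m,nH)^G\to H^0(P,n\chi)^G\to H^0(Z_m^{ss},nH)^G$$
are injective. Their composite is bijective for large divisible $n$. Hence $P^{ss}=Z_m^{ss}$, and (2) and (3) follow. ∎

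## 5. Construction of the moduli space

For a reduced Gorenstein curve with $\omega$ ample, $\omega^4$ is very ample and has no higher cohomology [Ca]. Put $r=7(g-1)$.

Let $P$ parametrize curves in $\mathcal A_g$ together with bases of $H^0(\omega)$ and $H^0(\omega^4)$. Then $\mathcal A_g=[P/G]$, where $G=GL_g\times GL_r$.

Let $\lambda_n$ be the determinant of the bundle with fibres $H^0(\omega^n)$. Mumford's relation $\lambda_n=\binom n2\kappa+\lambda$ extends from $\overline{\mathcal M}_g$ to $\mathcal A_g$. Since $\lambda$ and $\lambda_4$ are trivial on $P$, every $\lambda_n$ is torsion there. The map from $P$ to the Hilbert scheme is quasi-affine, so $\lambda_{4n}$ is ample on $P$ for $n\gg0$. Hence *$P$ is quasi-affine*. Choose $Z$ as in §4.

Take a rational $c>0$ and put $s'=s(1-6c)-c$. Choose $c$ so small that
$$s'>0,\qquad s'+12rc<3,\qquad 4rc<1/6 .$$
The class
$$\chi=\kappa-s'\lambda-c\lambda_4=(1-6c)(\kappa-s\lambda)$$
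is a combination of $\lambda$ and $\lambda_4$, so it is given by a rational character of $G$.

### The nef class

Let $P^\circ\subset P$ be the locus of smooth curves without automorphisms. Take the closure of its universal curve in
$$Z\times\overline M_{g,1}\times\mathbb P^{g-1}\times\mathbb P^{r-1}.$$
For divisible $n$, the last three factors give three nef extensions of $\omega^n$. Here we use that the relative dualizing class on $\overline M_{g,1}$ is nef [HM, §6.D].

Blow up so that the sum $\mathcal L$ of these three sheaves is invertible. It is a quotient of a direct sum of nef line bundles, so it is nef. Flatten the family equivariantly, using the relative Hilbert scheme, and resolve the base. This gives $f:Z'\to Z$, an isomorphism over $P^\circ$. On $Z'$ put
$$N=n^{-2}\langle\mathcal L,\mathcal L\rangle-s'\lambda-c\lambda_4 .$$
Here $\langle\ ,\ \rangle$ is the Deligne pairing, and $\lambda,\lambda_4$ are regarded as characters. The degree of $\langle\mathcal L,\mathcal L\rangle$ on a curve is the self-intersection of $\mathcal L$ on the surface above it. So $N$ is nef.

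A point $x\in P^\circ(\mathbb K)$ gives a curve $C$ and two lattices, $\Lambda\subset H^0(\omega_C)$ and $\Lambda'\subset H^0(\omega_C^4)$. As $x$ moves in its orbit, all pairs of lattices occur. The bundle $\frac1n\mathcal L$ induces the metric
$$L'=\max\big(L_\Lambda,\ \tfrac14FS(\Lambda')\big).$$
The Deligne pairing commutes with base change and is unchanged by pullback to a higher model. Therefore
$$\operatorname{ht}_N(x)=E(L')-s'\operatorname{vol}\Lambda-c\operatorname{vol}\Lambda', \tag{5.1}$$
where $\operatorname{vol}$ is length relative to the lattices of the stable model.

Suppose the lattices are $H^0(\omega_{\mathcal X})$ and $H^0(\omega_{\mathcal X}^4)$ for a Gorenstein model $\mathcal X$ with $\omega_{\mathcal X}$ ample. The stable model has canonical singularities, so $\omega_{\rm st}\le\omega_{\mathcal X}$. Thus $L'=\omega_{\mathcal X}$, and (5.1) is the height of the lattice that $\mathcal X$ defines in $\chi$.

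This applies to every $x$ reducing into $P$. Hence $N=D+\chi$ with $D$ invariant and supported off $f^{-1}P$.

### The hypotheses of Proposition 4.1

We state the next lemma in the generality needed in §6.

**Lemma 5.1.** *Let $\Phi$ be a function of lattices such that*
$$0<\Phi(\Lambda_2)-\Phi(\Lambda_1)\le b\cdot\operatorname{length}(\Lambda_2/\Lambda_1)\qquad\text{whenever }\Lambda_1\subsetneq\Lambda_2,$$
*where $b+4rc<3$. Suppose $(\Lambda,\Lambda')$ minimizes $E(L')-\Phi(\Lambda)-c\operatorname{vol}\Lambda'$. Then $\Lambda=H^0(\omega_{\mathcal X})$ and $\Lambda'=H^0(\omega_{\mathcal X}^4)$ for some $\mathcal X\in\mathcal A_g(R)$.*

*Proof.* Put $\theta=\max(L'-L_\Lambda)$. Replacing $\Lambda'$ by $t^{4\theta}\Lambda'$ changes $L'$ to $L_\Lambda$. By (2.2) the energy drops by at least $\theta$, while the last term rises by $4rc\theta$. So $\theta=0$.

Enlarging the lattices to $H^0(L_\Lambda)$ and $H^0(L_\Lambda^4)$ does not change $L'$. By minimality, they already equal these modules.

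For a weighted basis of $\Lambda$, compare with the pair $(\Lambda_\varepsilon,\ t^{4\varepsilon\max w_i}\Lambda')$, whose metric is $L_{\Lambda_\varepsilon}$. Lemma 2.1 gives $\sum c_v\le(b+4rc)\sum w_i$. Now apply Theorem 3.1. ∎

Taking $\Phi=s'\operatorname{vol}$ gives the second hypothesis of Proposition 4.1.

For the first hypothesis, let $z\in P^\circ(\mathbb C)$. Then $\operatorname{wt}_N(z,\rho)$ is the value of (5.1) for a constant curve and lattices of the form $\bigoplus t^{-u_i}R\sigma_i$ and $\bigoplus t^{-u'_j}R\sigma'_j$. Write $u^\pm=\max(\pm u,0)$.

A smooth nonhyperelliptic canonical curve is Chow semistable [Mu]. Applied to the weights $u_i^+$, this says
$$E(L_\Lambda)\ge\frac{4g-4}g\sum u_i^+\ge3\sum u_i^+ .$$
Also $E(L')\ge\theta:=\max(L'-\omega_{\rm st})$ by (2.2), and $u_i\le\theta$ and $u'_j\le4\theta$. Combine the two energy bounds with coefficients $s'/3$ and $1-s'/3$. This gives
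$$\operatorname{wt}_N(z,\rho)\ge s'\sum u_i^-+c\sum (u'_j)^-+(1-s'/3-4rc)\,\theta .$$
The right side is positive unless $\rho$ is trivial.

So Proposition 4.1 applies. Sections on $\mathcal A_g$ and on $\overline{\mathcal M}_g$ are the same, because the complement has codimension two. We have proved:

**Proposition 5.2.** *The open substack of $\mathcal A_g$ defined by condition (4) of Theorem A has good moduli space $\overline M_g(\alpha)$, on which $K+\alpha\delta$ is ample.*

## 6. Identification of the semistable curves

To finish Theorem A, we prove (4)⇒(3), then (1)⇔(2), and then that (1) and (2) together imply (4). The implication (3)⇒(2) is trivial.

### 6.1. Proof of (4)⇒(3)

Let $\sigma$ be a section of $n\chi$ on $\mathcal A_g$. Let $C/\mathbb K$ be smooth and without automorphisms. Then $\sigma$ is integral on a minimal model of $C$, because that model lies in $\mathcal A_g$. Every Gorenstein model with $\omega$ ample has at least the same height, so $\sigma$ is integral on it too.

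Hence $\sigma$ extends to the normalization of the closure of $\mathcal A_g$ in the stack of reduced Gorenstein curves with $\omega$ ample. A test configuration of $X$ as in (3) lifts to this normalization. If $\sigma(X)\ne0$, then $n\chi$ has a nonzero section on $\mathbb P^1$, so the weight is nonnegative.

### 6.2. Weights of test configurations

The computations and degenerations in §§6.2–6.4 are of the kind used in [AFS, AFSW, GMP].

At a point $q$ of type $A_n$, the generator $dx/y$ of $\omega$ has a pole of order $m+1$ on each branch. Here $m=2h-1$ if $n=2h$, and $m=h$ if $n=2h+1$. We count smooth points as type $A_0$.

Let $V_q$ be the quotient of $\omega_q$ by the forms with at most simple poles. It has basis $x^jdx/y$ for $0\le j<h$. Duality on the seminormalization, which is connected, shows that
$$H^0(\omega)\to\bigoplus_qV_q\quad\text{is surjective.} \tag{6.1}$$

Consider a test configuration whose central fibre $X_0$ has singularities of type $A$. At an isolated fixed point $z\in X_0$ that is not a node, all branches have the same tangent weight $\pm u_z$, with $u_z>0$. Call $z$ *attracting* or *repelling* according to the flow as $t\to0$. The weight of the test configuration is
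$$\sum_{z\text{ repelling}}u_z\beta_{n(z)}-\sum_{z\text{ attracting}}u_z\beta_{n(z)}. \tag{6.2}$$

Indeed, a component with tangent weights $\pm u$ contributes $u(m^2-m'^2)$ to $\kappa$, where $m$ and $m'$ belong to its attracting and repelling points. The action on the kernel of (6.1) is trivial. The space $V_z$ contributes $\pm u_zh^2$ to $\lambda$ for even $n$, and $\pm u_zh(h+1)/2$ for odd $n$, with the plus sign if $z$ is attracting.

### 6.3. Proof of (2)⇒(1)

To prove (a), take $Q=\{q\}$ and no links. To prove (b), first replace each link of type 3 with a smooth end by the corresponding link of type 2, and let $Q$ be the set of all ends. In both cases, add the dangling lines at points of $Q$ to the collection, as links $y^2=x$ of type 0.

In type $n$, give $(x,y)$ the weights $(a,b)=(1,\frac{n+1}2)$ if $n$ is odd, and $(a,b)=(2,n+1)$ if $n$ is even. Give $t$ weight 1.

Take the weighted blow-up of $X\times\mathbb A^1$ at $Q\times\{0\}$. Each exceptional curve is a completion of $y^2=x^{n+1}$. It is attached by nodes, and its origin is repelling with $u=1$.

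For each link $U:y^2=f(x)$, the functions $t^ax$ and $t^by$ are regular near the strict transform of $\overline U\times\{0\}$. They contract it to the origin of the surface $y^2=t^{2b}f(x/t^a)$, and define an isomorphism elsewhere near it. Perform these contractions. Each produces an attracting point of the same type as $U$, with $u=1$.

The dualizing sheaf of the new central fibre has positive degree on all components except smooth rational curves with just two nodes. This uses that dangling lines and smooth ends occur only in types $n\ge4$. Contracting the components of degree zero does not change the weight, and gives a test configuration in $\mathcal A_g$.

By (6.2), its weight is $\beta(q)$ in case (a), and $\sum\beta(q)-\sum\beta(U_i)$ in case (b). So (2) implies (1).

### 6.4. Proof of (1)⇒(2)

Take a test configuration of $X$ with $X_0\in\mathcal A_g$. An isolated smooth fixed point lies on a dangling line, whose other fixed point is singular and has the opposite tangent weight. So we may restrict (6.2) to singular points, provided we replace $\beta_{n(z)}$ by the weight $\beta(z)$ computed in $X_0$.

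*Attracting points.* The points flowing to an attracting singular point $z$ form an open set, the spectrum of a positively graded ring. Modulo $t$, this ring is $\mathbb C[x,y]/(y^2-x^{n+1})$. Lift the relation homogeneously and complete the square. The fibre over $t=1$ is then a link $U_z$ of type $n$.

These links are pairwise disjoint. A dangling line at $z$ gives a smooth end of $U_z$, so $\beta(z)\le\beta(U_z)$.

*Repelling points.* At a repelling singular point $z$, the parameters of the versal deformation have weights of sign opposite to that of $t$. So the family is formally trivial at $z$, and $z$ is the limit of a point $q_z\in X$ of the same type.

Suppose $q_z$ has a dangling line. Its closure has degree $m-1$. The corresponding component through $z$ has degree $m+m'\le m-1$, so $m'=-1$ and it is dangling too. Hence $\beta(z)\ge\beta(q_z)$.

Put $u_q=u_z$ if $q=q_z$, and put $u_q=0$ for the other singular points of $X$.

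*Comparison.* We claim that $u_q\ge u_z$ whenever $q$ is an end of $U_z$ that is singular and not a node.

The components of $X_0$ with nontrivial action correspond to invariant valuations on $\widetilde X\times\mathbb A^1$, where $\widetilde X$ is the normalization. Each is monomial, with value 1 on $t$ and some value $u>0$ on a local parameter at a point $p\in\widetilde X$. Call this component $R(p,u)$. Its tangent weights are $\pm u$.

On the normalized total space, the components with given $p$ form a chain ordered by $u$. The closure of the orbit of $p$ meets the one with largest $u$, at its repelling point.

The branches at $z$ are the $R(p,u_z)$, where $p$ runs over the places at infinity of $U_z$. If $p$ lies over $q$, the limit of $q$ is singular and not a node. It is the repelling point of some $R(p,u)$ with $u\ge u_z$. This proves the claim.

The weight of the test configuration is therefore at least
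$$\int_0^\infty\Big(\sum_{u_q>\tau}\beta(q)-\sum_{z\text{ attracting},\ u_z>\tau}\beta(U_z)\Big)\,d\tau .$$
Nodes have weight zero. So the claim, together with (a) and (b), shows that the integrand is nonnegative.

### 6.5. Proof that (1) and (2) imply (4)

**Lemma 6.1.** *Let $X\in\mathcal A_g$ satisfy (a). Let $\mathcal X$ be a smoothing of $X$ over $R$, and put $\Lambda=H^0(\omega_{\mathcal X})$. Then $L_\Lambda=\omega_{\mathcal X}$, and every weighted basis satisfies $\sum c_v\le\frac{17}6\sum w_i$.*

*Proof.* The outer vertices of $\mathcal X$ are exactly those of the dangling lines. Indeed, the vertex of a dangling line is the boundary of a closed disc, so it is outer. Conversely, an outer vertex with no other vertex behind it gives a dangling line. By ampleness, its singular point $q$ is not a node. So $\Omega_q$ has positive genus and cannot lie behind another outer vertex.

Thus $\omega_{\mathcal X}$ and $\omega_{\rm st}$ agree away from the dangling lines and the singular points that are not nodes. On these, $\Lambda$ generates $\omega_{\mathcal X}$ by (6.1). So $L_\Lambda=\omega_{\mathcal X}$. On inner components, $m_p$ is the number $m$ of §6.2 at singular points, and is zero at smooth points.

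By (6.1), the matrix of $H^0(\omega_X)\to\bigoplus V_q$ has a nonzero maximal minor. Laplace expansion gives disjoint subsets $I_q$ of the weighted basis, each mapping to a basis of $V_q$. We may number $I_q$ as $\sigma_{q,0},\dots,\sigma_{q,h-1}$ so that $x^jdx/y$ has nonzero coefficient in $\sigma_{q,j}$.

Let $W_q$ be the total weight of $I_q$. For every branch $p$ at $q$,
$$W_q\ge\sum_{j<h}n_p(\operatorname{ord}_px^j).$$

On an inner branch, write $n_p(u)=\sum_{i=1}^m\gamma_i\max(i-u,0)$ with $\gamma_i\ge0$. This branch contributes $\sum\gamma_ii^2$ to $\sum c_v$.

* In type $A_{2h}$ we have $h\le3$ by (a), and $W_q\ge\sum\gamma_i\lfloor(i+1)^2/4\rfloor$. So the branch contributes at most $\frac{25}9W_q$.
* In type $A_{2h+1}$ we have $W_q\ge\sum\gamma_i\,i(i+1)/2$. So the branch contributes at most $\frac{2h}{h+1}W_q$.

For a dangling line at a point of type $A_{2h+1}$, the set $I_q$ restricts to a basis of $H^0(\mathbb P^1,\mathcal O(h-1))$. Here $c_v$ is Mumford's multiplicity for the induced weighted filtration of this space. Chow semistability of the rational normal curve [Mu] gives $c_v\le\frac{2(h-1)}hW_q$.

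By (a), a point of odd type has $h\le2$, or has $h=3$ and a dangling line. Its total contribution is at most $\frac83W_q$ in the first case. In the second it is at most $(\frac32+\frac43)W_q=\frac{17}6W_q$. ∎

Now let $X$ satisfy (1) and (2). Choose $x\in P^\circ(\mathbb K)$ reducing to a point of $P$ over $X$. Let $\mathcal X$ be the corresponding family and $(\Lambda_0,\Lambda'_0)$ its lattices. By Proposition 4.1, it suffices to show that $x$ is minimal.

For a lattice $\Lambda$, put
$$\ell^+=\operatorname{length}\frac{\Lambda+\Lambda_0}{\Lambda_0},\qquad \ell^-=\operatorname{length}\frac{\Lambda_0}{\Lambda\cap\Lambda_0}.$$
For $\eta\in[0,1]$, define
$$\Phi_\eta=(1-\eta)\,s'(\ell^+-\ell^-)+\eta\Big(\frac1{2g}\ell^+-\frac{17}6\ell^-\Big),\qquad F_\eta=E(L')-\Phi_\eta-c\operatorname{vol}\Lambda'.$$
Each $\Phi_\eta$ satisfies the hypothesis of Lemma 5.1, and $F_0=\operatorname{ht}_N$ up to a constant.

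Consider the rays $\rho(t^\tau)\gamma x$, with $\gamma\in G(R)$ and $\rho$ in the diagonal torus. Along such a ray, $\ell^\pm$ are linear in $\tau$, with slopes that are piecewise linear functions of $\rho$ alone. So $x$ minimizes $F_\eta$ exactly when all initial slopes of $F_\eta$ are nonnegative. By (H2), this is a finite set of affine inequalities in $\eta$.

These inequalities hold at $\eta=1$. To see this, take $\tau$ small and put $\theta=\max(L'-L_{\Lambda\cap\Lambda_0})$. Lemmas 2.1 and 6.1 and inequality (2.2) give
$$E(L')\ge E(\Lambda_0)-\tfrac{17}6\ell^-+\theta .$$
Since $L'\le\omega_{\mathcal X}+\theta$, we have $\ell^+\le g\theta$ and $\operatorname{vol}\Lambda'-\operatorname{vol}\Lambda_0'\le4r\theta$. So $F_1$ increases by at least $(1-\frac12-4rc)\theta\ge0$.

Suppose the inequalities fail at $\eta=0$. Let $\eta_0>0$ be the least value at which they all hold. Then some ray has initial slope zero for $F_{\eta_0}$, and negative initial slope for $F_0$.

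For small $\tau>0$, the points of this ray minimize $F_{\eta_0}$. By Lemma 5.1 they reduce into $P$. By (H1), $\rho$ therefore defines a test configuration of $X$ in $\mathcal A_g$. Its weight is a positive multiple of the initial slope of $F_0$, so it is negative. This contradicts (2).

Hence $x$ is minimal. Together with Proposition 5.2, this proves Theorem A. ∎

## 7. The critical values

Put $\xi=3-s$, so that $\alpha=(5+2\xi)/(9+\xi)$. In the table of §1, the bridges and the points $A_3$, $A_5$ without dangling lines have weights
$$a=1-\xi,\qquad b=1-3\xi .$$
The remaining nonzero weights are
$$\tau_1=2-\xi,\quad\tau_2=3-4\xi,\quad\tau_3=2-3\xi,\quad\tau_4=2-9\xi,\quad\tau_5=1-6\xi .$$
A link of weight $\tau_i$ has one singular end. A point of weight $\tau_i$ is an end of at most one link in a disjoint collection.

### 7.1. The list is complete

For fixed $g$, only finitely many inequalities occur in the definition of stability. So at a critical value there is a stable curve for which some inequality is an equality, without being an identity in $\xi$.

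By stability, all weights in this equality are nonnegative. Its links and points form paths and cycles. Cut these at the nodes. Equality holds on each piece, and on some piece it is not an identity.

On a cycle, the alternating sum of the weights is a multiple of $a-b=2\xi$, so it vanishes only if it vanishes identically. The piece is therefore a path. After adding a terminal 0 where needed, its weights form a sequence
$$\tau,\ v_1,\dots,v_k,\ \tau',\qquad v_i\in\{a,b\},\quad\tau,\tau'\in\{0,\tau_1,\dots,\tau_5\},$$
with alternating sum zero. Equalities in (a) also have this form.

If $k\ge1$, then $\tau,\tau'\le a$. For a terminal link, apply (b) to that link alone. For a terminal point, apply (b) to the path with the adjacent link removed.

**The case $k=0$.** The equation $\tau=\tau'\ge0$ gives $\xi=2,\frac34,\frac23,\frac29,\frac16$ when one side is 0. The only other solution is $\xi=\frac13$, from $\tau_1=\tau_2$.

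**The case $k\ge1$ and $\xi>\frac13$.** Here $b<0$, so all $v_i$ equal $a$. Even $k$ gives the equation of the previous case. Odd $k$ gives $\tau+\tau'=a$ with $\tau,\tau'\in\{0,\tau_2,\tau_3\}$. The solutions are:

| ends | $0,0$ | $0,\tau_2$ | $0,\tau_3$ | $\tau_2,\tau_2$ | $\tau_2,\tau_3$ | $\tau_3,\tau_3$ |
|---|---|---|---|---|---|---|
| $\xi$ | $1$ | $2/3$ | $1/2$ | $5/7$ | $2/3$ | $3/5$ |

**The case $k\ge1$ and $\xi\le\frac13$.** The bounds $0\le\tau\le a$ leave three possible ends: $0$; $\tau_5$, if $\xi\le\frac16$; and $\tau_4$, if $\frac18\le\xi\le\frac29$.

The equation says $\tau-\tau'\in2\xi\mathbb Z$ for even $k$, and $\tau+\tau'\in a+2\xi\mathbb Z$ for odd $k$. There are four possibilities.

* The ends $(0,0)$ give $\xi=1/n$ with $n\ge3$ odd.
* The ends $(0,\tau_4)$ with $k$ even give $\xi=2/n$ with $n$ odd. So $\xi\in\{\frac29,\frac2{11},\frac2{13},\frac2{15}\}$.
* The ends $(\tau_4,\tau_4)$ give $\xi=3/n$ with $n$ odd. So $\xi\in\{\frac15,\frac3{17},\frac3{19},\frac17,\frac3{23}\}$.
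* All other cases give $\xi=1/n$ with $n\ge5$.

These are exactly the values in Theorem B.

**Parity.** If both ends are nonzero, the path and its dangling lines cover the whole curve. Then $g$ is the sum of $\lfloor n/2\rfloor$ over the types $n$ in the path.

For $\xi=\frac57$ and $\frac35$, this gives $g=4+k$, which is odd. For $\xi=\frac3{17},\frac3{19},\frac3{23}$, the equation is $2\tau_4=a+2j\xi$ with $j=0,1,3$ respectively. The number of $b$'s is congruent to $j$ modulo 2, so $g\equiv1+j\pmod2$.

### 7.2. Every value occurs

Read each sequence below as link, point, link, and so on. The notation $(a,b)^j$ means $j$ repetitions.

| $\xi$ | sequence |
|---|---|
| $2,\ 1,\ \frac34,\ \frac23$ | $(\tau_1),\ (a),\ (\tau_2),\ (\tau_3)$ respectively |
| $\frac12$ | $\tau_3,a$ |
| $\frac1{2j+3}$, $j\ge0$ | $b,(a,b)^j$ |
| $\frac1{2j+6}$, $j\ge0$ | $\tau_5,(a,b)^j$ |
| $\frac2{2j+9}$, $0\le j\le3$ | $\tau_4,(a,b)^j$ |
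| $\frac57$ | $\tau_2,a,\tau_2$ |
| $\frac35$ | $\tau_3,a,\tau_3$ |
| $\frac3{17+2j}$, $j=0,1,3$ | $\tau_4,(a,b)^j,a,\tau_4$ |

Realize the links by smooth curves, joined at singular points of the indicated types.

In the first five rows, attach the chain to a smooth nonhyperelliptic curve of any genus at least 3. Use the final tacnode in the second row, and a node at each free end otherwise. This gives every large genus.

In the last three rows, replace one $a$ by any odd number of $a$'s. This gives every large genus of the stated parity. For $\xi=\frac57$ it gives every odd $g\ge5$.

All components are smooth of positive genus, so every link lies in a single component. Hence the only links are the listed ones, up to removing a point from an elliptic tail.

Write the sequence as $v_1,\dots,v_l$, and put $S_0=0$ and $S_i=v_i-S_{i-1}$. In each row, at the stated value of $\xi$, all $S_i$ are nonnegative and $S_l=0$. So the weight $S_{i-1}+S_i$ of each link can be distributed to its two neighbours without exceeding their weights. This proves (b) for every subcollection of links, and (a) is clear.

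The curve is therefore stable at $\xi$. But $S_l$ is a nonconstant function of $\xi$, so inequality (b) for the whole chain fails on one side of $\xi$. This value is critical, which proves Theorem B. ∎
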